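\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{Question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\PP}{\mathcal P}
\numberwithin{equation}{section}

\begin{document}

\title[A local criterion for bi-Lipschitz embeddability]
{A local criterion for bi-Lipschitz embeddability into Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

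\begin{abstract}
We give a necessary and sufficient condition for a compact metric space to admit a bi-Lipschitz embedding into some Euclidean space. One player zooms in on the space. The other has to approximate each successive piece, at a finite resolution, by a Euclidean metric which does not decrease from one piece to the next. If she can do this in dimension $k$ with distortion $D$, then the whole space embeds into $\R^{O(k^2/\eta^2)}$ with distortion $(1+\eta)D$.

As an application, for fixed $k$, $D$ and $\eta$ we obtain a quasi-polynomial time algorithm which takes a finite metric space embeddable into $\R^k$ with distortion $D$ and embeds it into $\R^{O(k^2/\eta^3)}$ with distortion $(1+\eta)D$. Without an increase of dimension even a very rough approximation is known to be NP-hard.

The proofs rest on partitions of doubling spaces whose walls are snowflakes. Across such walls unrelated local embeddings can be joined without adding new coordinates.
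\end{abstract}

\maketitle

\section{Introduction}

\begin{definition}\label{def:game}
A pseudometric $\sigma$ on a set $A$ is \emph{$k$-Euclidean} if $\sigma(x,y)=\|f(x)-f(y)\|$ for some $f:A\to\R^k$.

Let $(X,d)$ be a metric space with $\diam X\le1$, let $k\in\N$, $D\ge1$ and $\delta_0,\delta_1,\ldots>0$. The \emph{zooming game} is played by Zoomer and Embedder. Put $A_0=X$. In round $n\ge1$ Zoomer picks a nonempty set $A_n\subset A_{n-1}$ with $\diam A_n\le2^{-n}$. In round $n\ge0$ Embedder answers with a $k$-Euclidean pseudometric $\sigma_n$ on $A_n$ such that, on $A_n$,
$$d-\delta_n\le\sigma_n\le Dd+\delta_n,\qquad\text{and}\qquad \sigma_n\ge\sigma_{n-1}-\delta_{n-1}\ \text{ if }n\ge1.$$
Embedder wins if she is able to answer in every round.
\end{definition}

Describing the metric spaces which admit bi-Lipschitz embeddings into Euclidean spaces is a long-standing problem, see \cite{Hei,Naor}. Two kinds of partial answers are known.
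\begin{itemize}
\item There are necessary conditions. Doubling is not sufficient \cite{Semmes,Laakso}, and by the recent solution of the Lang--Plaut problem \cite{OAI} it is not sufficient even together with embeddability into Hilbert space.
\item There are sufficient conditions. They cover snowflakes of doubling spaces \cite{Assouad} and Zolotov's $\operatorname{SRA}$-free spaces \cite{Z}, which include finite dimensional Alexandrov spaces of non-negative curvature. As pointed out in \cite{Z}, the latter condition is not a criterion.
\end{itemize}
We show that the zooming game gives a criterion, and that it determines the distortion up to a factor $1+\eta$. All spaces $\R^N$ carry the Euclidean norm. A map has \emph{distortion at most $D$} if after a rescaling it multiplies every distance by a factor in $[1,D]$.

\begin{theorem}\label{EmbThm}
For $k\in\N$, $D\ge1$ and $0<\eta\le1$ there exists $p$ with the following property. Let $X$ be a metric space with $\diam X\le1$ on which Embedder has a winning strategy for $k$, $D$ and $\delta_n=2^{-n}(n+2)^{-p}$. Then $X$ embeds into $\R^N$, $N=12k^2\lceil10/\eta\rceil^2$, with distortion at most $(1+\eta)D$.
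\end{theorem}

Conversely, if $X$ embeds into $\R^k$ with distortion $D$, then Embedder wins by repeating one and the same metric.

\begin{corollary}\label{Criterion}
A compact metric space of diameter at most $1$ admits a bi-Lipschitz embedding into some Euclidean space if and only if, for some $k$ and $D$, Embedder has a winning strategy with $\delta_n=2^{-n-\sqrt n}$.
\end{corollary}

At the resolution used in Theorem \ref{EmbThm} the set $A_n$ has only polynomially many points in $n$, while $X$ may have exponentially many. Embedder's answers depend on the history of the play, so adjacent pieces of $X$ may receive entirely different metrics. The theorem says that these discrepancies, which occur at every scale, cost only a bounded number of dimensions.

The game is determined \cite{GS}. So if a compact space does not embed, then for all $k$ and $D$ Zoomer can force a win in finitely many rounds. The non-embedding proofs in \cite{Laakso,OAI} pass to smaller and smaller pieces on which a hypothetical embedding is nearly extremal. By Corollary \ref{Criterion} a proof by zooming is always available.

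A special case is a theorem of Reifenberg type in which the local models are arbitrary subsets of $\R^k$. Compare \cite[Appendix 1]{CC}, where the model is $\R^k$ itself, and \cite{DT}, where $X$ already lies in a Euclidean space.

\begin{corollary}\label{Reif}
For $k\in\N$ there exists $q$ with the following property. Let $X$ be a compact metric space. Suppose that for all small $r$ every ball of radius $r$ carries a $k$-Euclidean pseudometric which differs from $d$ by at most $r|\log r|^{-q}$. Then $X$ admits a bi-Lipschitz embedding into some Euclidean space.
\end{corollary}

Our main application is that the criterion can be tested efficiently.

\begin{theorem}\label{AlgThm}
For $k\in\N$, $D\ge1$ and $0<\eta\le1$ there exist a constant $C$ and a deterministic algorithm with the following properties. Its input is a finite metric space $X$ with rational distances, and its running time is $\exp((\log|X|)^C)$ times a polynomial in the length of the input. If $X$ embeds into $\R^k$ with distortion at most $D$, then the algorithm returns an embedding of $X$ into $\R^N$ with distortion at most $(1+\eta)D$. Here $N\le C_0k^2/\eta^3$ and $C_0$ is an absolute constant.
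\end{theorem}

The output can be checked directly, so the algorithm either finds such an embedding or certifies that $X$ does not embed into $\R^k$ with distortion $D$. Semidefinite programming \cite{LLR} and the Johnson--Lindenstrauss lemma \cite{JL} give the same distortion in dimension $O(\eta^{-2}\log|X|)$. We know of no earlier quasi-polynomial algorithm for which both dimension and distortion are independent of $|X|$.

Some increase of dimension is needed, unless NP has quasi-polynomial algorithms. Indeed, Matou\v sek and Sidiropoulos \cite[Theorem 1.2]{MS} proved that for each $k\ge3$ it is NP-hard to distinguish spaces which embed into $\R^k$ with a constant distortion from those which require distortion $|X|^{c/k}$.

The proofs use special partitions. For a partition $\PP$ of $X$ let $\PP(x)$ be the cell containing $x$, and let
$$\dep_\PP(x)=\dist(x,X\setminus\PP(x))$$
be the \emph{depth} of $x$. It is $1$-Lipschitz, or identically $\infty$ if there is only one cell. A \emph{$\rho$-chain} with $T$ steps is a sequence $x_0,\dots,x_T$ with $d(x_i,x_{i+1})\le\rho$. We say that $X$ has the \emph{$(k,\Gamma,B)$-packing property} if, whenever $\rho\le t\le B\rho$, a $\rho$-separated subset of diameter at most $t$ has at most $(\Gamma t/\rho)^k$ points.

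\begin{theorem}\label{WallThm}
For $k,S,M\in\N$ and $\Gamma\ge1$ there exists $B\ge160$ with the following property. Let $X$ be a finite metric space with the $(k,\Gamma,B)$-packing property and let $r>0$. Then there are $S$ partitions of $X$ such that
\begin{enumerate}
\item\label{WDiam} all cells have diameter at most $4r$;
\item\label{WDeep} each point has depth greater than $r/B$ in all but at most $2k$ of the partitions;
\item\label{WSnow} in each partition, if $\rho\le r/B$, then every $\rho$-chain which consists of points of depth at most $\rho$ and has ends at distance $\ell\ge B\rho$ has at least $M\ell/\rho$ steps.
\end{enumerate}
\end{theorem}

Property (\ref{WSnow}) says that the walls between the cells are snowflakes. A Lipschitz map can be made almost constant at small scales along such walls, at almost no cost in its Lipschitz constant. After this the two sides of a wall do not interact. The flattening destroys the lower Lipschitz bound, and we restore it by Nash's spirals \cite{Nash} within the same $3k$ coordinates.

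Let us comment on earlier work. The closest results are the gluing theorems of Seo \cite{Seo}, Romney \cite{Romney} and Zolotov \cite[Theorem 3]{Z}. They join embeddings of a subset and of the Whitney balls of its complement. These pieces must be embedded at all scales, and each application adds coordinates. Theorem \ref{EmbThm} needs only approximate embeddings and glues at infinitely many scales.

Several ingredients have known sources. Partitions with properties like (\ref{WDiam}) and (\ref{WDeep}) are standard \cite{Christ,GKL,HK}. Chains are used to recognize snowflakes in \cite{TW}, and Lipschitz functions are flattened on purely unrectifiable sets in \cite{Bate,AGPP}. Scales with polynomially growing ratios are also used in \cite{Fukano}. Dynamic programming over a hierarchy of partitions follows \cite{Arora,Talwar}.

Finally, we note the limitations of the criterion. It is not an inequality of curvature type, since it still refers to Euclidean metrics on finite pieces. Also, the relative error $2^n\delta_n$ tends to zero, so the criterion gives no shortcut for a space containing arbitrarily small copies of itself. Proposition \ref{Example} shows that a constant relative error would not suffice.

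\section{Proof of Theorem \ref{WallThm}}

All balls are closed. We often \emph{cut} a chain into consecutive pieces, ending each piece at the first point where a given quantity reaches a given threshold. The last piece may fail to reach the threshold. We call it the remainder and do not count it.

Put $q=\lceil(160\Gamma)^k\rceil$, $\nu=\lceil(16\Gamma)^k\rceil$ and $\mu=1/(3200\nu M)$.

\textit{Step 1: a rough function.}
For each $t>0$ there are $1$-Lipschitz functions $\xi_{t,1},\dots,\xi_{t,q}$ on $X$ such that
\begin{equation}\label{Coord}
t\le d(x,y)\le2t\quad\Longrightarrow\quad|\xi_{t,i}(x)-\xi_{t,i}(y)|\ge t/2\ \text{ for some }i.
\end{equation}
Indeed, color a maximal $t/8$-separated set with $q$ colors so that points of the same color are more than $10t$ apart. Take the distance functions to the color classes, and zero for an empty class. The color of the point nearest to $x$ works.

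Put $\lambda_n=\mu^{2n}r$. For $n=gq+i$ with $g\ge0$ and $1\le i\le q$ define
$$\xi_n=\xi_{\lambda_{gq},i},\qquad \omega_n=\mu^nr\,\dist(\xi_n/\lambda_n,\Z).$$
Let $\omega$ be the sum of the $\omega_n$ over those $n\ge1$ for which $\lambda_n$ is at least the minimal distance in $X$. The function $\omega_n$ is $\mu^{-n}$-Lipschitz, and $0\le\sum_{l>n}\omega_l\le\mu^{n+1}r$. Splitting the sum at the index $n$ with $\lambda_{n+1}<d(x,y)\le\lambda_n$ gives
\begin{equation}\label{Holder}
|\omega(x)-\omega(y)|\le3\sqrt{r\,d(x,y)}\qquad\text{if }d(x,y)\le r.
\end{equation}

\textit{Step 2: the cells.}
Fix and order a maximal $r/2$-separated set $Z$. A ball of radius $4r$ contains at most $\nu$ of its points. For $z\in Z$ put $g_z=d(z,\cdot)+\omega$. Given \emph{heights} $h_z\in[r,2r]$, assign each $x$ to the first $z$ with $g_z(x)\le h_z$. Such $z$ exists since $\omega\le\mu r$. This gives a partition satisfying (\ref{WDiam}). If $x$ and $y$ lie in different cells, then some $h_z$ lies between $g_z(x)$ and $g_z(y)$.

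\textit{Step 3: property (\ref{WSnow}) holds for all heights.}

\begin{claim}\label{TheClaim}
Let $\omega_n$ be a summand of $\omega$ and let $\rho\le\mu\lambda_n$. If $x_0,\dots,x_T$ is a $\rho$-chain of points of depth at most $\rho$ and $|\xi_n(x_T)-\xi_n(x_0)|\ge\lambda_n$, then $T\rho\ge32M\lambda_n$.
\end{claim}

\begin{proof}
Suppose not, and put $U=\mu^nr=\mu^{-n}\lambda_n$. For each $i$ there are $y$ with $d(x_i,y)\le\rho$ and $z\in Z$ such that $h_z$ lies between $g_z(x_i)$ and $g_z(y)$. Then $d(z,x_0)\le4r$, so at most $\nu$ points $z$ occur. Moreover,
$$|g_z(x_i)-h_z|\le2\mu^{-n}\rho+\mu U\le3\mu U.$$
The function $d(z,\cdot)+\sum_{l<n}\omega_l$ is $2\mu^{1-n}$-Lipschitz. Along the chain it changes by at most $64M\mu U=U/(50\nu)$. The summands with $l>n$ add up to at most $\mu U$. Hence all the numbers $\omega_n(x_i)$ lie in $\nu$ intervals of radius $(4\mu+\frac1{50\nu})U$.

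On the other hand, $\xi_n(x_i)/\lambda_n$ crosses an interval of length $1$ in steps of size at most $\mu$. So each point of $[0,U/2]$ is within $\mu U$ of some $\omega_n(x_i)$. This gives $\frac12\le10\nu\mu+\frac1{25}$, which is false.
\end{proof}

Let $B\ge2\mu^{-4q-1}$ and consider a chain as in (\ref{WSnow}). Its ends are distinct, so $\rho$ is at least the minimal distance in $X$. Let $g\ge0$ be the largest integer with $\rho\le\mu\lambda_{(g+1)q}$, and put $t=\lambda_{gq}$. Then $\rho>\mu^{4q+1}t$, so $\ell\ge2t$.

Cut the chain into pieces whose ends are at distance between $t$ and $2t$. There are at least $\ell/(4t)$ of them. By (\ref{Coord}), along each piece some $\xi_n$ with $gq<n\le(g+1)q$ changes by at least $t/2$. So the piece can be cut into at least $t/(8\lambda_n)$ parts along which $\xi_n$ changes by at least $\lambda_n$. By Claim \ref{TheClaim} the piece has at least $4Mt/\rho$ steps, and (\ref{WSnow}) follows.

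\textit{Step 4: choice of the heights.}
Let $H$ be a large integer, let $\gamma=(15H)^{-2}$ and let $B\ge2/\gamma$. We take the heights from the set $\{r+ir/H:1\le i\le H\}$. Fix a maximal $\gamma r$-separated set $Y$. Say that a height $h_z$ \emph{hits} $y\in Y$ if $|g_z(y)-h_z|\le7\sqrt\gamma\,r$. For given $z$ and $y$ at most one of the $H$ possible heights hits $y$, and none does if $d(z,y)>3r$. By (\ref{Holder}), if $x$ has depth at most $\gamma r$ in a partition, then a height of this partition hits the point of $Y$ nearest to $x$. So it suffices to ensure that no $y$ is hit more than $2k$ times.

We choose the $S|Z|$ heights one at a time. Let $b(y)$ be the number of hits of $y$ so far. For $z'\in Z$ put
$$V(z')=\sum_{y\in Y,\ d(y,z')\le r}H^{b(y)}.$$
Initially $1\le V(z')\le(450\Gamma H^2)^k$. A choice of a height for $z$ affects only the at most $\nu$ numbers $V(z')$ with $d(z,z')\le4r$. On average over the $H$ possibilities each of them is multiplied by at most $2$. So for some possibility each of them is multiplied by at most $2\nu$, and we take it. Each $V(z')$ is affected at most $\nu S$ times. In the end
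$$H^{b(y)}\le(2\nu)^{\nu S}(450\Gamma)^kH^{2k}\qquad\text{for all }y\in Y.$$
For large $H$ this gives $b(y)\le2k$. \qed

\section{Proof of Theorem \ref{EmbThm}}

We use Kirszbraun's theorem \cite{Kirszbraun}: an $L$-Lipschitz map from a subset of $\R^k$ to $\R^k$ has an $L$-Lipschitz extension to $\R^k$.

The first lemma flattens a snowflake. It is important that $R/s$ is only polynomial in $1/\ee$.

\begin{lemma}\label{Flatten}
For $k\in\N$ and $B\ge1$ there exists $a\in\N$ with the following property. Let $0<\ee\le\frac12$, $R>0$, $s=\ee^aR$ and $\Sigma\subset\R^k$. Suppose that for $s\le\rho\le R$ every $\rho$-chain in $\Sigma$ with ends at distance at least $B\rho$ has at least $5B$ steps. Then there is a $(1+\ee)$-Lipschitz map $u:\R^k\to\R^k$ such that $\|u(z)-z\|\le R$ for all $z$, and
$$\|u(z)-u(z')\|\le\ee\|z-z'\|\qquad\text{for }z,z'\in\Sigma\text{ with }\|z-z'\|\le2s.$$
\end{lemma}

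\begin{proof}
\textit{Step 1: a snowflake inequality.}
Define $\alpha\in(0,1]$ by $(2B)^\alpha=2$. We claim that a chain in $\Sigma$ with steps of lengths $l_i$ and ends at distance $\ell\le R$ satisfies
\begin{equation}\label{Snow}
\sum_il_i\max\{l_i,s\}^\alpha\ge\rho^{1+\alpha},\qquad\text{where }\rho=\frac{\ell}{2B}.
\end{equation}
We use induction on the number of steps. The claim is clear if $\rho\le s$ or if some $l_i\ge\rho$. Otherwise cut the chain into pieces whose ends are at distance between $\rho$ and $2\rho$. The cut points and the ends form a $2\rho$-chain, so there are at least $5B-1\ge4B$ pieces. By induction the sum is at least $4B(\rho/2B)^{1+\alpha}=\rho^{1+\alpha}$.

\textit{Step 2: flattening below one scale.}
For $s\le t\le R/2$ put
$$\varphi_t(l)=l\min\{1,(\max\{l,s\}/t)^\alpha\}.$$
Let $d_t(z,z')$ be the infimum of $\sum\varphi_t(l_i)$ over all chains in $\Sigma$ from $z$ to $z'$. We claim that
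$$\|z-z'\|\le8B\,d_t(z,z')+t.$$
Cut a chain at the threshold distance $t$, and consider a piece with ends at distance $\ell\ge t$. If its last step has length at least $t$, this step contributes at least $\ell/2$. Otherwise $\ell$ and all steps of the piece are at most $2t$, and by (\ref{Snow}) it contributes at least $(\ell/2B)^{1+\alpha}(2t)^{-\alpha}\ge\ell/(8B)$. The ends of the remainder are within distance $t$, and the claim follows.

Define $J_t:\Sigma\to\R^k$ coordinatewise by $J_t(z)_i=\inf_{z'\in\Sigma}(z_i'+8Bd_t(z,z'))$. Then $z_i-t\le J_t(z)_i\le z_i$. With $K=8B\sqrt k$ we get
\begin{equation}\label{Jt}
\|J_t(z)-z\|\le Kt,\qquad\|J_t(z)-J_t(z')\|\le K\varphi_t(\|z-z'\|).
\end{equation}

\textit{Step 3: averaging.}
Choose $E\ge4$ with $KE^{-\alpha}\le\frac12$. Put $\gamma=1+1/(18K)$, and let $n$ be the least integer with $9K\gamma^{-n}\le\ee$. For $0\le l\le n$ let $R_l=\ee RE^{-l}/(4K)$ and $\beta_l=\beta_0\gamma^l$, where $\sum\beta_l=1$. Then $\beta_0\le\gamma^{-n}$. The ratio $R_n/R$ is bounded below by a fixed power of $\ee$. So we can choose $a$ such that $K(2s/R_n)^\alpha\le\ee$, and in particular $s\le R_n$. On $\Sigma$ define
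$$u=\sum_{l=0}^n\beta_lJ_{R_l}.$$
By (\ref{Jt}) it satisfies the last assertion of the lemma.

Let $z,z'\in\Sigma$ be at distance $\ell>0$. Let $i$ be the largest index with $R_i\ge\ell$, or $0$ if there is none. By (\ref{Jt}), the ratio $\|J_{R_l}(z)-J_{R_l}(z')\|/\ell$ is at most $\frac12$ for $l<i$, at most $K$ for $l=i$, and at most $1+2KE^{i+1-l}$ for $l>i$. We have $\sum_{l>i}\beta_lE^{i+1-l}\le4\beta_i$ and $\sum_{l<i}\beta_l=18K(\beta_i-\beta_0)$. Therefore
$$\frac{\|u(z)-u(z')\|}{\ell}\le1-\frac12\sum_{l<i}\beta_l+9K\beta_i=1+9K\beta_0\le1+\ee.$$

The map $u$ moves points of $\Sigma$ by at most $KR_0=\ee R/4$. So it remains $(1+\ee)$-Lipschitz if we put $u(z)=z$ whenever $\dist(z,\Sigma)\ge R/4$. Extend it to $\R^k$ by Kirszbraun's theorem. A point within $R/4$ of $\Sigma$ is then moved by at most $(2+\ee)R/4+\ee R/4\le R$.
\end{proof}

\textit{Constants.}
Fix $k$, $D$, $\eta$, and put $m=\lceil10/\eta\rceil$ and $S=4km$. Take $B$ from Theorem \ref{WallThm} for $k$, $S$, $M=\lceil25D\rceil$ and $\Gamma=9D$. Take $a$ from Lemma \ref{Flatten} for $k$ and $5DB$. Define
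$$\ee_i=c\,(i+2)^{-2},\qquad t_0=1,\qquad t_{i+1}=\ee_i^{a+7}t_i.$$
In this section $C$ denotes constants which depend only on $k$, $D$, $\eta$, and not on $c$ or $p$. We take $c>0$ small in terms of these constants, and then $p$ large. Note that $\sum\ee_i\le c$.

Suppose that Embedder has a winning strategy on $X$. She then has one on every subset. By compactness, embeddability into $\R^N$ with a given distortion is determined by finite subsets. So we assume that $X$ is finite and has at least two points.

If $2^p\ge8B$, then $X$ has the $(k,9D,B)$-packing property. Indeed, let $A$ be a $\rho$-separated set of diameter $t\le B\rho$, where $2^{-n-1}<t\le2^{-n}$. Let Zoomer play $A$ up to round $n$. Since $\delta_n\le\rho/4$, the answer realizes $A$ as a $\rho/2$-separated subset of $\R^k$ of diameter at most $2Dt$. Comparing volumes gives $|A|\le(9Dt/\rho)^k$.

\textit{Scales and cells.}
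We will construct one map $X\to\R^{3k}$ for each pair $(b,h)$ with $1\le b\le m$ and $1\le h\le S$. Fix such a pair. Put $r_0=1$ and $e_0=\ee_0$. For $j\ge1$ and $i=b+(j-1)m$ put
$$r_j=t_i,\quad e_j=\ee_i,\quad w_j=e_jr_j,\quad s_j=e_j^{a+3}r_j,\quad r_j'=e_j^4s_j=t_{i+1}.$$
Thus $r_j>w_j>s_j>r_j'>r_{j+1}$, and each term is at most $e_j$ times the preceding one. We use this without comment to absorb constants. For $j\ge0$ put $\tau_j=r_{j+4}$.

For $j\ge1$ let $\mathcal U_j$ and $\mathcal V_j$ be the $h$-th partitions given by Theorem \ref{WallThm} for $r=r_j$ and for $r=e_js_j$ respectively. Define the set of \emph{good points}
$$G_j=\{x:\ \dep_{\mathcal U_j}(x)>r_j/B,\ \ \dep_{\mathcal V_j}(x)>e_js_j/B\}.$$
For fixed $b$ and $j$, each point belongs to $G_j$ for all but at most $4k$ values of $h$.

Next we make the partitions $\mathcal U_j$ nested. Let $J$ be the first index for which $5r_J$ is less than the minimal distance in $X$. Let $\PP_J=\mathcal U_J$ be the partition into points. For $j=J-1,\dots,1$ mark a point in each cell of $\PP_{j+1}$, and form $\PP_j$ by uniting the cells whose marked points lie in the same cell of $\mathcal U_j$. Put $\PP_0=\{X\}$ and write $\dep_j=\dep_{\PP_j}$. Cells of $\PP_j$ have diameter at most $5r_j$. It follows that
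\begin{equation}\label{Depth}
\dep_j\ge\dep_{\mathcal U_j}-5r_{j+1},\qquad\text{and so}\qquad\dep_j\ge r_j/(2B)\ \text{ on }G_j.
\end{equation}
Also $\dep_{j+1}\le\dep_j$. For $Q\in\PP_j$, $j\ge1$, we denote by $Q^+$ the cell of $\PP_{j-1}$ which contains it.

\begin{definition}\label{def:adm}
A family of maps $\Phi_Q:Q\to\R^{3k}$, where $Q\in\PP_j$ and $0\le j<J$, is \emph{admissible} if the following holds for all $x,y\in Q$, with $\ell=d(x,y)$.
\begin{enumerate}
\item[(A1)] $\|\Phi_Q(x)-\Phi_Q(y)\|\le(1+\frac1m)D\ell+\tau_j$.
\item[(A2)] $\|\Phi_Q(x)-\Phi_Q(y)\|\ge(1-\frac1m)\ell-\tau_j$ if $x\in G_{j+1}$ and $\ell\le r'_{j+1}$, and also if $j=0$ and $\ell\ge r_1$.
\item[(A3)] $\|\Phi_Q(x)-\Phi_Q(y)\|\le3De_j\ell+\tau_j$ if, for $i=j$ or for $i=j+1$, both $\dep_i(x)$ and $\ell$ are at most $3w_{i+1}$.
\item[(A4)] $\|\Phi_Q(x)-\Phi_{Q^+}(x)\|\le e_{j+1}w_{j+1}$ if $j\ge1$.
\end{enumerate}
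\end{definition}

None of these conditions compares maps on disjoint cells.

\begin{lemma}\label{Exist}
There is an admissible family. Moreover, it satisfies {\rm(A1)--(A3)} with $\tau_j/20$ in place of $\tau_j$, and {\rm(A4)} with half of its right-hand side.
\end{lemma}

\begin{proof}
\textit{Step 1: Embedder's answers.}
Let $n_0=0$. For $j\ge1$ let $n_j$ be the largest $n$ with $2^{-n}\ge5r_j$. These numbers strictly increase. The ratio $\tau_j/r_j$ is a product of at most $4m$ numbers $\ee_i^{a+7}$ with $i\le(j+4)m$. Hence for large $p$
$$\delta_{n_j}\le10r_j(j+2)^{-p}\le\tau_j/100\qquad\text{for all }j.$$
Given $Q\in\PP_j$, let Zoomer play the cell of $\PP_i$ containing $Q$ in the rounds $n_{i-1}<n\le n_i$, for $i=1,\dots,j$. Let $f_Q:Q\to\R^k$ realize the answer in round $n_j$. Since $\sum_{n\ge n_{j-1}}\delta_n\le\tau_{j-1}$, for $x,y\in Q$ we have
\begin{gather}
d(x,y)-\tau_j/100\le\|f_Q(x)-f_Q(y)\|\le Dd(x,y)+\tau_j/100,\label{Chart}\\
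\|f_{Q^+}(x)-f_{Q^+}(y)\|\le\|f_Q(x)-f_Q(y)\|+\tau_{j-1}\qquad(j\ge1).\label{Monot}
\end{gather}

We will take $\Phi_Q=\Psi_Q\circ f_Q$. The maps $\Psi_Q:\R^k\to\R^{3k}$ are constructed by induction on $j$ so that
\begin{enumerate}
\item[(I1)] $\Psi_Q$ is $\Lambda_j$-Lipschitz, where $\Lambda_{-1}=1$ and $\Lambda_{j-1}\le\Lambda_j\le\Lambda_{j-1}+Ce_{j+1}$;
\item[(I2)] if $x\in Q$ and $\dep_{j+1}(x)\le s_{j+1}$, then $\Psi_Q$ is $2e_{j+1}$-Lipschitz on the ball of radius $s_{j+1}/2$ about $f_Q(x)$.
\end{enumerate}
As $c$ is small, (I1) keeps $\Lambda_j\le1+\frac1m$. Fix $Q\in\PP_j$. We write $f=f_Q$, and $\ee,r,w,s,r'$ for $e_{j+1},r_{j+1},w_{j+1},s_{j+1},r'_{j+1}$.

\textit{Step 2: change of coordinates.}
If $j=0$, let $\Psi^0$ be the standard inclusion $\R^k\to\R^{3k}$. Let $j\ge1$. Choose a maximal set of points $x\in Q$ whose images $f(x)$ are $\tau_{j-1}/\ee$ apart. By (\ref{Monot}) the map $f(x)\mapsto f_{Q^+}(x)$ is $(1+\ee)$-Lipschitz on these images. Extend it to a $(1+\ee)$-Lipschitz map $T:\R^k\to\R^k$. By maximality and (\ref{Monot}),
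\begin{equation}\label{Change}
\|T(f(x))-f_{Q^+}(x)\|\le4\tau_{j-1}/\ee\le s\qquad\text{for all }x\in Q.
\end{equation}
Put $\Psi^0=\Psi_{Q^+}\circ T$.

\textit{Step 3: flattening.}
Let $\Sigma$ be the closed $s$-neighborhood of $f(W)$, where $W=\{x\in Q:\dep_{j+1}(x)\le s\}$. Put $R=\ee^3r$, so that $s=\ee^aR$.

Consider a $\rho$-chain in $\Sigma$ with $s\le\rho\le R$ and with ends at distance at least $5DB\rho$. Replace each of its points by a point of $W$ whose image is within distance $s$ of it. By (\ref{Chart}) we obtain a $4\rho$-chain in $X$ with ends at distance at least $4B\rho$. By (\ref{Depth}) its points have depth at most $2s$ in $\mathcal U_{j+1}$. So Theorem \ref{WallThm}(\ref{WSnow}) shows that it has at least $MB\ge25DB$ steps.

Thus Lemma \ref{Flatten} applies with the constant $5DB$ and gives a map $u$. Let $\Psi^1$ be the convolution of $\Psi^0\circ u$ with a standard mollifier supported in the ball of radius $s/2$. Then $\Psi^1$ is $\Lambda$-Lipschitz, where $\Lambda=(1+\ee)^2\Lambda_{j-1}\le2$. Its differential is $C/s$-Lipschitz, and $\|\Psi^1-\Psi^0\|\le2(R+s)$. It satisfies (I2), since $\Psi^0\circ u$ is $2\ee$-Lipschitz on the ball of radius $s$ about each point of $f(W)$.

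\textit{Step 4: spirals.}
Intersect $Q\cap G_{j+1}$ with the cells of $\mathcal V_{j+1}$, and let $E_1,E_2,\dots$ be the images of the nonempty intersections under $f$. By (\ref{Chart}) they have diameters at most $5D\ee s$ and mutual distances at least $\ee s/(2B)$. Choose $C/(\ee s)$-Lipschitz functions $\chi_\nu:\R^k\to[0,1]$ equal to $1$ within distance $\ee s/(10B)$ of $E_\nu$ and to $0$ beyond distance $\ee s/(5B)$. Their supports are disjoint.

Let $L_\nu$ be the differential of $\Psi^1$ at some point of $E_\nu$. On the support of $\chi_\nu$ we have $\|d\Psi^1-L_\nu\|\le C\ee$. Since $\|L_\nu\|\le\Lambda$, there are $v_1,\dots,v_k\in\R^k$ with
$$\|L_\nu z\|^2+\sum_i\langle v_i,z\rangle^2=\Lambda^2\|z\|^2\qquad\text{for all }z\in\R^k.$$
Choose orthonormal vectors $g_1,g_1',\dots,g_k,g_k'\in\R^{3k}$ orthogonal to the range of $L_\nu$. With $\lambda=\ee^2s$ define
$$H_\nu(z)=\lambda\sum_{i=1}^k\Big(g_i\cos\frac{\langle v_i,z\rangle}{\lambda}+g_i'\sin\frac{\langle v_i,z\rangle}{\lambda}\Big),\qquad\Psi_Q=\Psi^1+\sum_\nu\chi_\nu H_\nu.$$
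The linear map $L_\nu+\chi_\nu\,dH_\nu$ has norm at most $\Lambda$. Where $\chi_\nu=1$ it is $\Lambda$ times an isometry. Almost everywhere on the support of $\chi_\nu$ it differs from $d\Psi_Q$ by at most $C\ee$, because $\|H_\nu\|\le C\ee^2s$. This proves (I1).

If $\dep_{j+1}(x)\le3w$, then by (\ref{Depth}) the point $x$ is at distance at least $r/(3B)$ from $G_{j+1}$. So for such $x\in Q$
\begin{equation}\label{NoSpiral}
\Psi_Q=\Psi^1\quad\text{on the ball of radius }4Dw\text{ about }f(x).
\end{equation}
In particular (I2) holds for $\Psi_Q$.

\textit{Step 5: admissibility.}
Condition (A1) follows from (I1) and (\ref{Chart}). We have $\|\Psi_Q-\Psi^0\|\le C\ee^3r$. Together with (\ref{Change}) this gives (A4), and together with (\ref{Chart}) it gives the case $j=0$, $\ell\ge r_1$ of (A2).

Let $x\in Q\cap G_{j+1}$ and $\ell\le r'=\ee^4s$. The point $f(y)$ lies in the ball of radius $2Dr'$ about $f(x)$. On this ball some $\chi_\nu$ equals $1$, and $dH_\nu$ varies by at most $Cr'/\lambda\le C\ee$. So there $d\Psi_Q$ is within $C\ee$ of a fixed linear map which is $\Lambda$ times an isometry. This proves (A2).

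For $i=j+1$ condition (A3) follows from (I2), since $4Dw_{j+2}\le s/2$. Let $i=j\ge1$ and $\dep_j(x)\le3w$. Then $\dep_j(x)\le s_j$, so $\Psi_{Q^+}$ is $2e_j$-Lipschitz on the ball of radius $s_j/2$ about $f_{Q^+}(x)$. By (\ref{Change}), the map $T\circ u$ sends the ball of radius $5Dw$ about $f(x)$ into that ball. Hence $\Psi^1$ is $3e_j$-Lipschitz on the ball of radius $4Dw$ about $f(x)$. Now (A3) follows from (\ref{NoSpiral}) and (\ref{Chart}).
\end{proof}

\begin{lemma}\label{Glue}
Given an admissible family, there is a $(1+\frac2m)D$-Lipschitz map $\Phi:X\to\R^{3k}$ such that
$$\|\Phi(x)-\Phi(y)\|\ge(1-\tfrac2m)d(x,y)$$
if $d(x,y)\ge r_1$, and also if $x\in G_j$ and $r_{j+1}\le d(x,y)\le r_j'$ for some $j\ge1$.
\end{lemma}

\begin{proof}
\textit{Step 1: smoothing.}
Let $Q\in\PP_j$ and $\kappa=r_{j+3}$. Choose a maximal $\kappa$-separated set $Z\subset Q$. Normalizing the functions $\max\{2\kappa-d(z,\cdot),0\}$, $z\in Z$, gives a partition of unity $\{\varphi_z\}$ on $Q$. By the packing property,
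$$\sum_z|\varphi_z(x)-\varphi_z(y)|\le C\min\{1,d(x,y)/\kappa\}.$$
Put $\wt\Phi_Q=\sum_z\varphi_z\Phi_Q(z)$. By (A1) we have $\|\wt\Phi_Q-\Phi_Q\|\le Cr_{j+3}$. Next, if $i\in\{j,j+1\}$, $\dep_i(x)\le2w_{i+1}$ and $d(x,y)\le w_{i+1}$, then
\begin{equation}\label{Flat}
\|\wt\Phi_Q(x)-\wt\Phi_Q(y)\|\le Ce_jd(x,y).
\end{equation}
Indeed, the difference equals $\sum_z(\varphi_z(x)-\varphi_z(y))(\Phi_Q(z)-\Phi_Q(x))$. Only points $z$ within $d(x,y)+2\kappa$ of $x$ contribute. For them $\|\Phi_Q(z)-\Phi_Q(x)\|\le Ce_j(d(x,y)+\kappa)$, by (A3) and $\tau_j\le e_j\kappa$.

\textit{Step 2: definition of $\Phi$.}
For $1\le i<J$ define $\Delta_i:X\to\R^{3k}$ by $\Delta_i=\wt\Phi_Q-\wt\Phi_{Q^+}$ on each $Q\in\PP_i$. By (A4),
\begin{equation}\label{Incr}
\|\Delta_i\|\le2e_{i+1}w_{i+1}.
\end{equation}
Let $\theta_i:X\to[0,1]$ be a $1/w_{i+1}$-Lipschitz function equal to $0$ where $\dep_i\le w_{i+1}$ and to $1$ where $\dep_i\ge2w_{i+1}$. Put
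$$\Phi=\wt\Phi_X+\sum_{i=1}^{J-1}\theta_i\Delta_i.$$
On a cell $Q\in\PP_j$, $j<J$, this can be written as
\begin{equation}\label{Tele}
\Phi=\wt\Phi_Q-\sum_{i\le j}(1-\theta_i)\Delta_i+\sum_{i>j}\theta_i\Delta_i.
\end{equation}
The map $(1-\theta_i)\Delta_i$ is $Ce_{i-1}$-Lipschitz on each cell of $\PP_i$. For points more than $w_{i+1}$ apart this follows from (\ref{Incr}). For closer points we may assume that $\theta_i<1$ at one of them, and then it follows from (\ref{Incr}) and from (\ref{Flat}) applied to the cell and to its parent. So the first sum in (\ref{Tele}) is $Cc$-Lipschitz on $Q$.

\textit{Step 3: the upper bound.}
Let $\ell=d(x,y)>0$, and let $j$ be the last index for which $x$ and $y$ lie in the same cell $Q\in\PP_j$. For $i>j$ both points have $\dep_i\le\ell$. If $\ell\le w_{i+1}$, then $\theta_i$ vanishes at both of them. Otherwise $\|\Delta_i\|\le2e_{i+1}\ell$. So the second sum in (\ref{Tele}) contributes at most $4c\ell$.

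If $\ell\le w_{j+2}$, then $\wt\Phi_Q$ contributes at most $Cc\ell$ by (\ref{Flat}). Otherwise it contributes at most $(1+\frac1m)D\ell+Cr_{j+3}\le((1+\frac1m)D+Cc)\ell$ by (A1).

\textit{Step 4: the lower bound.}
Let $x\in G_j$ and $r_{j+1}\le\ell\le r_j'$. Then $j<J$, and by (\ref{Depth}) the cell $Q=\PP_{j-1}(x)$ contains $y$. Apply (\ref{Tele}) to $Q$. By (\ref{Incr}) the second sum has norm at most $2cr_{j+1}\le2c\ell$. Also $\|\wt\Phi_Q-\Phi_Q\|\le Cr_{j+2}\le Cc\ell$. So (A2) gives $\|\Phi(x)-\Phi(y)\|\ge(1-\frac1m-Cc)\ell$. If $\ell\ge r_1$, the same argument applies with $Q=X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{EmbThm}]
Let $\Phi^{b,h}$ be the map given by Lemmas \ref{Exist} and \ref{Glue} for the pair $(b,h)$. Consider
$$F=(mS)^{-1/2}\big(\Phi^{b,h}\big)_{b,h}:X\to\R^{3kmS}=\R^N.$$
It is $(1+\frac2m)D$-Lipschitz.

Let $t_{i+1}<d(x,y)\le t_i$. If $b\not\equiv i\pmod m$, then either $d(x,y)\ge r_1$ or $r_{j+1}\le d(x,y)\le r_j'$ for some $j\ge1$. In both cases the lower bound of Lemma \ref{Glue} holds for all but at most $4k=S/m$ values of $h$. So it holds for a proportion at least $(1-\frac1m)^2$ of all pairs $(b,h)$. The distortion of $F$ is therefore at most
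$$\frac{1+2/m}{(1-2/m)(1-1/m)}\,D\le\Big(1+\frac{10}m\Big)D\le(1+\eta)D.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollaries \ref{Criterion} and \ref{Reif}]
If a metric space is a finite union of subsets which admit bi-Lipschitz embeddings into Euclidean spaces, then it admits one itself \cite[Theorem 3.2]{LP}. By compactness it suffices to find $n_0$ such that every set $A$ of diameter at most $2^{-n_0}$, with its metric multiplied by $2^{n_0}$, satisfies the hypothesis of Theorem \ref{EmbThm} for $\eta=1$.

In Corollary \ref{Criterion} take $n_0$ with $2^{-\sqrt{n+n_0}}\le(n+2)^{-p}$ for all $n\ge0$. Embedder follows her strategy on $X$, pretending that Zoomer has played $A$ in the first $n_0$ rounds. The converse implication was noted in the introduction.

In Corollary \ref{Reif} take $D=1$ and $q=p+1$. For large $n_0$ Embedder can always answer with $|\sigma_n-d|\le\delta_n/2$, and then $\sigma_n\ge\sigma_{n-1}-\delta_{n-1}$.
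\end{proof}

The following variant of Laakso's example \cite{Laakso} shows that $2^n\delta_n$ cannot be kept constant.

\begin{proposition}\label{Example}
For every $\ee>0$ there is a compact space of diameter $1$ which has no bi-Lipschitz embedding into Hilbert space, and on which Embedder wins with $k=3$, $D=2$ and $\delta_n=\ee2^{-n}$.
\end{proposition}

\begin{proof}
Let $L\ge4$ be an even integer such that $\theta=1/L\le\ee/4$. For $g\ge0$ put $\ell_g=L^{-2g}$ and $h_g(t)=\theta\max\{\dist(t,\ell_g\Z)-\ell_g/4,0\}$. Let $X\subset\ell_\infty$ consist of the points $(t,w_0h_0(t),w_1h_1(t),\dots)$ with $t\in[0,1]$ and $w_g\in\{0,1\}$. Fix such a representation for each point.

If $g<g'<g''$ and $h_g(t),h_{g'}(t)>0$, then $h_g(t)\ge\theta\ell_{g'}/4\ge L^2h_{g''}(t)$. In round $n$ let $r=2^{-n}$, and let $t_n$ be the first coordinate of some point of $A_n$. Call $g$ active if $\theta r\le h_g(t_n)\le2r$. By the above at most two indices are active. Let $\sigma_n$ be given by the coordinates $t$ and $w_gh_g(t_n)$, $g$ active. Each $h_g$ varies by at most $\theta r$ on $A_n$, and $w_g$ is constant on $A_n$ if $h_g(t_n)>2r$. Hence $d-2\theta r\le\sigma_n\le\sqrt3(d+2\theta r)$ and $\sigma_n\ge\sigma_{n-1}-6\theta r$. So Embedder wins.

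Now let $f$ be a non-contracting map from $X$ to Hilbert space. Each sequence $w$ gives an isometric copy of $[0,1]$ in $X$. Suppose that $w$ vanishes from the index $g$ on, and that $f$ stretches the distance between two consecutive multiples of $\ell_g$ in this copy by a factor $\kappa$. The two choices of $w_g$ give two midpoints of this interval, at distance $\theta\ell_g/4$. By the parallelogram law, for one of the choices $f$ stretches one half of the interval by at least $(\kappa^2+\theta^2/16)^{1/2}$. The same then holds for one of its subintervals between consecutive multiples of $\ell_{g+1}$. By induction $f$ is not Lipschitz.
\end{proof}

\section{Proof of Theorem \ref{AlgThm}}

We may assume that $X$ embeds into $\R^k$ with distortion at most $D$, since on other inputs we can stop the algorithm when the time runs out. It is enough to achieve distortion $(1+O(\eta))D$. We take $D$ and all constants of the previous sections to be rational. In this section $C$ depends only on $k$, $D$ and $\eta$. Let $\Delta$ be the \emph{spread} of $X$, that is, the ratio of its largest and smallest nonzero distances.

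\textit{Step 1: an algorithm for small spread.}
We show that the embedding of Theorem \ref{EmbThm} can be found in time $\exp((2+\log\Delta)^C)$ times a polynomial. Rescale $X$ to diameter $1$. The proofs of Theorem \ref{WallThm} and Lemma \ref{Glue} are polynomial time constructions. So it remains to find an admissible family for each pair $(b,h)$. Note that $J\le C(2+\log\Delta)$.

For $Q\in\PP_j$ choose a maximal $\tau_j/(100D)$-separated set $Z_Q\subset Q$ and a nearest point map $\pi_Q:Q\to Z_Q$. Call a map $Q\to\R^{3k}$ a \emph{candidate} if it factors through $\pi_Q$ and its values lie in the lattice $\frac{\tau_j}{100k}\Z^{3k}$ and have norm at most $4D$. Since $X$ embeds into $\R^k$, we have $|Z_Q|\le(Cr_j/\tau_j)^k\le(j+2)^C$. There are at most $\exp(C(j+2)^2)$ possible values. So each cell has at most $\exp((J+2)^C)$ candidates.

There is an admissible family which consists of candidates. Indeed, Embedder wins on $X$, so Lemma \ref{Exist} applies. Translate all its maps by one vector so that $\Phi_X$ vanishes somewhere. Then $\|\Phi_Q\|\le3D$ by (A1) and (A4). Replace $\Phi_Q(x)$ by the lattice point nearest to $\Phi_Q(\pi_Q(x))$. This changes $\Phi_Q$ by at most $\tau_j/10$, which fits within the margin given by Lemma \ref{Exist}.

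Now go through the cells from $j=J-1$ to $j=0$. Call a candidate for $Q$ \emph{feasible} if it satisfies (A1)--(A3) and if every cell of $\PP_{j+1}$ inside $Q$ has a feasible candidate which satisfies (A4) with respect to it. For $j=J-1$ the last requirement is omitted. All feasible candidates are found by exhaustive search. By the previous paragraph the cell $X$ has one. Going back through the cells, we obtain an admissible family.

\textit{Step 2: reduction of the spread.}
This step is the usual collapsing of small clusters. Let $n=|X|$, let $m$ and $N$ be as in Theorem \ref{EmbThm} and its proof, and put $D'=(1+\eta)D$ and $H=\lceil100mnND'\rceil$. For each $i\in\Z$ we construct $F_i:X\to\R^{2N}$ such that
\begin{enumerate}
\item[(a)] $F_i$ is $(1+\frac1m)D'$-Lipschitz and $\|F_i\|\le\sqrt NH^{i+m-1}$;
\item[(b)] $F_i(x)=F_i(y)$ if $d(x,y)\le H^{i+1}$;
\item[(c)] $\|F_i(x)-F_i(y)\|\ge(1-\frac1m)d(x,y)$ if $H^{i+3}\le d(x,y)\le H^{i+m-2}$.
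\end{enumerate}

Let $E$ be a class of the equivalence relation generated by $d(x,y)\le H^{i+m}$. Choose a maximal $H^i$-separated set $Z\subset E$ and a nearest point map $\pi:E\to Z$. The spread of $Z$ is at most $nH^m$, which is polynomial in $n$. Step 1 gives $\phi:Z\to\R^N$ which multiplies distances by factors in $[1,D']$.

Let $\psi:\R\to\R$ have slope $0$ within distance $2D'H^{i+1}$ of every coordinate of every point of $\phi(Z)$, and slope $1$ elsewhere. The set where the slope is $0$ has measure at most $H^{i+2}$. Define $F_i$ on $E$ by applying $\psi$ to each coordinate of $\phi\circ\pi$, and then wrapping each coordinate by arc length onto the circle of radius $H^{i+m-1}$ about the origin of $\R^2$.

Property (b) holds by the choice of $\psi$. Property (a) follows from (b) and $d(x,\pi(x))\le H^i$ for points in one class, and from the bound on $\|F_i\|$ for points in different classes. In (c) the map $\pi$ loses at most $2H^i$ and the map $\psi$ at most $\sqrt NH^{i+2}$. The wrapping is applied to arcs of at most $2D'/H$ radians. Together these losses are less than $d(x,y)/m$.

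For $1\le b\le m$ let $F^b$ be the sum of the $F_i$ over $i\equiv b\pmod m$. We include only the indices $i$ for which $H^{i+m+1}$ is at least the minimal distance and $H^i\le\diam X$. Their number is polynomial in the length of the input. Let $H^l<d(x,y)\le H^{l+1}$, and let $i\equiv b$ satisfy $l-m\le i<l$. In $F^b(x)-F^b(y)$ the terms with indices greater than $i$ vanish by (b). The terms with smaller indices contribute at most $4\sqrt NH^{i-1}\le d(x,y)/m$ by (a). So $F^b$ is $(1+\frac2m)D'$-Lipschitz. By (c), for all but five values of $b$ we have $\|F^b(x)-F^b(y)\|\ge(1-\frac2m)d(x,y)$.

Therefore $(F^1,\dots,F^m):X\to\R^{2Nm}$ has distortion $(1+O(\eta))D$, and $2Nm=O(k^2/\eta^3)$. Computing the coordinates to polynomially many digits preserves this bound. \qed

\section{Open problems}

\begin{Question}
Can the running time in Theorem \ref{AlgThm} be made polynomial for fixed $k$, $D$ and $\eta$? Can the dimension be made linear in $k$?
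\end{Question}

\begin{Question}
How slowly may $2^n\delta_n$ tend to zero in Theorem \ref{EmbThm}? In particular, is it enough to take $\delta_n=c\,2^{-n}(n+2)^{-p}$ with an absolute exponent $p$ and $c=c(k,D,\eta)$?
\end{Question}

\end{document}
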